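# Approximate Vertex Connectivity in Near-Linear Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pettie, Saranurak and Yin proved that storing all pairwise vertex connectivities of an undirected graph takes $\Omega(n^2)$ bits. They conjectured that $(1+\epsilon)$-approximations need only $\tilde O(n/\epsilon^2)$ bits. We show that near-linear space suffices for some constant approximation factor, but not for every constant. A 30-approximation of all vertex connectivities can be stored in $O(n\log^5 n)$ bits and constructed in polynomial time. The conjecture itself is false: a $1.0001$-approximation needs $n(\log n)^{\omega(1)}$ bits, and for every $\delta>0$ there is a precision $\epsilon=1/\mathrm{polylog}\,n$ that needs $n^{2-\delta}$ bits.

## 1. Introduction

Let $G=(V,E)$ be a simple, undirected, unweighted graph on $n$ vertices. Let $\kappa(u,v)$ be the maximum number of internally vertex-disjoint $u$–$v$ paths, where an edge $uv$ counts as a path. An *$\alpha$-approximate oracle* is a data structure that, given $u\ne v$ and no access to $G$, returns a number between $\kappa(u,v)$ and $\alpha\kappa(u,v)$. A *labeling scheme* is an oracle that stores one label per vertex and reads only the labels of $u$ and $v$.

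### Previous results

All pairwise *edge* connectivities fit in $O(n\log n)$ bits, as a Gomory–Hu tree [6]. Whether vertex connectivity has a similarly small representation was a long-standing question.

Vertex connectivities up to $k$ can be stored in $O(kn\log n)$ bits by the certificates of Nagamochi and Ibaraki [12]. Izsak and Nutov [9] gave $O(k\log^3n)$-bit labels that determine $\min\{\kappa(u,v),k+1\}$. Pettie, Saranurak and Yin [14] proved that $\Omega(kn)$ bits are necessary, and hence $\Omega(n^2)$ bits in general. Nutov [13] extended this lower bound to $k$-connected graphs.

This leaves approximation. The best known lower bound for $(1+\epsilon)$-approximate oracles is $\Omega(n/\epsilon^2)$ bits, for $\epsilon=\Omega(n^{-1/2})$ [14]. That paper conjectures that $\tilde O(n/\epsilon^2)$ bits suffice. We know of no earlier oracle with $n^{2-\Omega(1)}$ bits for any constant approximation factor.

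### New results

**Theorem 1.** Every graph has a 30-approximate labeling scheme of total length $O(n\log^5n)$ bits. It can be constructed in expected polynomial time, and all its answers are correct. Within the same space, a centralized oracle answers queries in $\tilde O(\sqrt n)$ worst-case time, and in polylogarithmic time on average over all pairs.

**Theorem 2.** For every integer $c\ge2$, a $\bigl(1+(\log n)^{-(3c+1)}\bigr)$-approximate oracle needs $n^{2-1/c-o(1)}$ bits in the worst case.

**Theorem 3.** A $1.0001$-approximate oracle needs
$$n\cdot\exp\Bigl(\Omega\bigl((\log\log n)^2/\log\log\log n\bigr)\Bigr)=n(\log n)^{\omega(1)}$$
bits in the worst case.

Both lower bounds hold for any query time, and for randomized oracles that answer each query correctly with probability $2/3$. Each refutes the conjecture of [14]. Theorem 2 rules out every bound of the form $n^{2-\delta}\,\mathrm{poly}(1/\epsilon)$ with $\delta>0$. Theorems 1 and 3 together show that the best approximation factor achievable in $\tilde O(n)$ space is a constant strictly greater than 1.

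We also determine the optimal maximum label length. For exact answers it is $\tilde\Theta(n)$ [9, 14].

**Corollary 4.** For every constant $\alpha\ge30$, the optimal maximum label length of an $\alpha$-approximate labeling scheme is $\tilde\Theta(\sqrt n)$.

### Techniques and credit

The main new tool is Theorem 6. It assigns one height function to each terminal, so that comparing the heights of two terminals gives a separator between them. On average over any prescribed set of pairs, these separators are within a factor 22 of minimum. Their sizes can be estimated by sampling vertices. The analysis charges to a reference solution, in the spirit of Brodal and Fagerberg's analysis of edge orientations [2].

Section 3 limits the number of terminals that need a height at any one vertex. It uses the refinement step of Bellenbaum and Diestel [1] and the potential function of Cygan et al. [3].

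The lower bounds simulate the decoder of a locally decodable code by a flow. The passage from directed to undirected graphs follows Lando and Nutov [10]. Deleting vertices by making them common neighbours appears in Huang et al. [8]. Theorem 3 uses matching vector codes [4, 15] and the induced-matching construction of Fischer et al. [5].

**Notation.** $N(U)$ is the set of vertices outside $U$ with a neighbour in $U$, and $N[U]=U\cup N(U)$. "With high probability" means with probability $1-n^{-c}$ for any desired constant $c$.

## 2. Separators from height functions

Let $G_0$ be a graph and let $Z$ be a finite linearly ordered set of *terminals*. Each terminal $w$ has a set $A_w\subseteq V(G_0)$. Let $\lambda(u,v)$ be the maximum number of vertex-disjoint $A_u$–$A_v$ paths. A path may consist of a single vertex.

Suppose each terminal $w$ has a *height function* $h_w:V(G_0)\to\{0,1,2,\dots\}\cup\{\infty\}$.

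- Terminal $w$ *marks* $x$ if $x\in A_w$, or if $x$ has a neighbour $y$ with $h_w(y)>h_w(x)$.
- Of two terminals, the *lower* one at $x$ is the one whose pair $(h_w(x),w)$ is lexicographically smaller.

Define
$$C(u,v)=\{x:\ \text{the lower of }u,v\text{ at }x\text{ marks }x\}.$$
Membership of $x$ in $C(u,v)$ is determined by one height and one bit from each of $u$ and $v$.

**Lemma 5.** For any height functions, $C(u,v)$ meets every $A_u$–$A_v$ path. Hence $|C(u,v)|\ge\lambda(u,v)$.

*Proof.* Suppose a path from $A_u$ to $A_v$ avoids $C(u,v)$. Its first vertex is marked by $u$, so $v$ is lower there. Likewise $u$ is lower at its last vertex. So the path has consecutive vertices $x,y$ with $v$ lower at $x$ and $u$ lower at $y$. Since $v$ does not mark $x$ and $u$ does not mark $y$,
$$(h_v(y),v)\le(h_v(x),v)<(h_u(x),u)\le(h_u(y),u).$$
Thus $v$ is lower at $y$, a contradiction. ∎

**Theorem 6.** For every simple graph $H$ on $Z$ there are random height functions such that
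$$\mathbb E\sum_{uv\in E(H)}|C(u,v)|\ \le\ 22\sum_{uv\in E(H)}\lambda(u,v).$$
They can be sampled in expected polynomial time, and $\Pr[j\le h_w(x)<\infty]\le2^{1-j}|E(H)|$ for all $w,x,j$.

### Construction

For each edge $uv$ of $H$, use Menger's theorem to fix a partition $(L_{uv},S_{uv},L_{vu})$ of $V(G_0)$ such that

- $|S_{uv}|=\lambda(u,v)$;
- no edge joins $L_{uv}$ to $L_{vu}$;
- $A_u\cap L_{vu}=A_v\cap L_{uv}=\emptyset$.

Say that $u$ *beats* $v$ at $x$ if $x\in L_{uv}$, and that they *tie* at $x$ if $x\in S_{uv}$. Let $b_x(w)$ be the number of $H$-neighbours that $w$ does not beat at $x$.

The idea is to place $w$ just above a random sample of the terminals it beats, taken at rate $1/(2b_x(w))$. The same randomness is used at every vertex $x$.

A *random tree of type $w$* is defined recursively. Its root has type $w$. For each $H$-neighbour $v$ of $w$, take an independent rate-one Poisson process on $(0,1/2]$. Each point of this process gives the root a child of type $v$, and the point is called the child's *time*. Each child is the root of an independent random tree of its own type.

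Let $a$ be a node of type $w$ and let $x\in V(G_0)$. If $b_x(w)=0$, put $h_a(x)=\infty$. Otherwise, call a child of $a$ *$x$-active* if $w$ beats its type at $x$ and its time is at most $1/(2b_x(w))$. The type $v$ of an active child has $b_x(v)>0$. Let $h_a(x)$ be the maximum length of a downward path from $a$ in which every step goes to an $x$-active child. Thus
$$h_a(x)=1+\max\{h_{a'}(x):a'\text{ is an }x\text{-active child of }a\},\qquad \max\emptyset=-1. \tag{1}$$

Give each terminal $w$ an independent random tree of type $w$, and let $h_w$ be the height function of its root.

### Proof of Theorem 6

Fix a vertex $x$. At $x$, let $W_w$ be the set of terminals that $w$ beats, $\ell_w$ the number that beat $w$, and $s_w$ the number that tie with $w$. Write $b_w=b_x(w)=\ell_w+s_w$. Let $\sigma$ be the number of edges $uv$ of $H$ with $x\in S_{uv}$, so that $\sum_ws_w=2\sigma$. For any nonnegative numbers $z_v$,
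$$\sum_w\sum_{v\in W_w}z_v=\sum_v\ell_vz_v\le\sum_vb_vz_v. \tag{2}$$

**Step 1: the active trees are small.** For $b_w>0$, let $m_j(w)$ be the expected number of $x$-active paths of length $j$ from a root of type $w$. For $b_w=0$, put $m_j(w)=0$. Then
$$b_wm_{j+1}(w)\le\tfrac12\sum_{v\in W_w}m_j(v).$$
By (2) and induction,
$$\sum_wb_wm_j(w)\le2^{-j}\sum_wb_w\le2^{1-j}|E(H)|.$$
This proves the tail bound. It also shows that $h_w(x)$ is almost surely finite when $b_w>0$.

To compute all heights, generate the children of a node only when it is reached by an $x$-active path for some $x$. The expected number of generated nodes is polynomial. Times matter only through comparisons with the numbers $1/(2b)$ for $1\le b\le|Z|$.

**Step 2: the probability of marking.** Say that a node $a$ of type $w$ marks $x$ if $x\in A_w$, or if $h_a(y)>h_a(x)$ for some neighbour $y$ of $x$. Let $q_w$ be the probability that the root of a random tree of type $w$ marks $x$. Put
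$$R_w=\sum_{v\in W_w}q_v,\qquad Q=\sum_wb_wq_w.$$
By (2), $\sum_wR_w\le Q$. We claim that
$$b_wq_w\le\tfrac32s_w+\tfrac12R_w. \tag{3}$$

If $\ell_w=0$, then $b_w=s_w$ and (3) is immediate. Suppose $\ell_w>0$. Then $x\notin A_w$.

Call a child of the root a *candidate* if its type does not beat $w$ at $x$ and its time is at most $1/(2\ell_w)$. Let $y\in N[x]$. If $v$ beats $w$ at $x$, then $w$ does not beat $v$ at $y$, because no edge joins $L_{vw}$ to $L_{wv}$. Hence $b_y(w)\ge\ell_w>0$, and **every $y$-active child is a candidate**.

Call a candidate *early* if its time is at most $1/(2b_w)$, and *late* otherwise. Call it *clean* if its type is in $W_w$ and it does not mark $x$, and *dirty* otherwise. Order the candidates $a$ by decreasing value of
$$g_a=\max_{y\in N[x]}h_a(y),$$
breaking ties at random. We have the following fact.

> $(*)$ If there is no candidate, or the first candidate is early and clean, then the root does not mark $x$.

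With no candidate, the root has height $0$ throughout $N[x]$. If the first candidate $a$ is early and clean, then it is $x$-active and $h_a(x)=g_a$. By (1), the root has height at least $1+g_a$ at $x$, and at most $1+g_a$ at every $y\in N[x]$. This proves $(*)$.

Let $\mathcal L_i$ be the event that the $i$-th candidate exists and is late. Given the number, types and subtrees of the candidates, their times are independent and uniform on $(0,1/(2\ell_w)]$. The order does not depend on these times. So
$$\Pr[\mathcal L_i]\le1-\ell_w/b_w=s_w/b_w. \tag{4}$$
Let $\mathcal D$ be the event that some early candidate is dirty. Bounding its probability by the expected number of such candidates gives
$$\Pr[\mathcal D]\le(s_w+R_w)/(2b_w). \tag{5}$$
By $(*)$, $q_w\le\Pr[\mathcal L_1]+\Pr[\mathcal D]$, which proves (3).

Summing (3) over $w$ gives $Q\le3\sigma+Q/2$. Therefore
$$Q\le6\sigma. \tag{6}$$

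**Step 3: the cost of marking.** For $wv\in E(H)$, let
$$\pi_{wv}=\Pr[w\text{ marks }x\text{ and }h_w(x)\le h_v(x)].$$
Then $\Pr[x\in C(u,v)]\le\pi_{uv}+\pi_{vu}$. The $H$-neighbours $v\notin W_w$ contribute at most $b_wq_w$ to $\sum_v\pi_{wv}$. We claim that
$$\sum_{v\in W_w}\pi_{wv}\le5s_w+R_w. \tag{7}$$

If $b_w=0$, then $h_w(x)=\infty$, while $h_v(x)$ is almost surely finite for $v\in W_w$. So the sum is zero.

Suppose $b_w>0$, and consider a random tree of type $w$. Call an $x$-active child $a$ of the root *special* if, after $a$ and its subtree are deleted, the root marks $x$ and has height at most $h_a(x)$ at $x$. By (1), a special child is strictly higher at $x$ than every other $x$-active child. So there is at most one special child.

The Mecke formula [11, Chapter 4] says that a Poisson process $\Pi$ with intensity $\nu$ satisfies
$$\mathbb E\sum_{a\in\Pi}\psi(a,\Pi\setminus\{a\})=\int\mathbb E\,\psi(a,\Pi)\,d\nu(a)$$
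for nonnegative measurable $\psi$. Apply it to the children of the root, recorded with their types, times and subtrees. The active children of each type $v\in W_w$ have total intensity $1/(2b_w)$. Each carries an independent tree with the same distribution as the tree of terminal $v$. Hence
$$\Pr[\text{a special child exists}]=\frac1{2b_w}\sum_{v\in W_w}\pi_{wv}. \tag{8}$$

If $\ell_w=0$, then (8) bounds the sum by $2b_w=2s_w$, which gives (7).

Now let $\ell_w>0$, and suppose none of $\mathcal L_1,\mathcal L_2,\mathcal D$ occurs. After any one child is deleted, the first remaining candidate, if there is one, is early and clean. By $(*)$, no child is special. So (4), (5) and (8) give
$$\sum_{v\in W_w}\pi_{wv}\le2b_w\Bigl(\frac{2s_w}{b_w}+\frac{s_w+R_w}{2b_w}\Bigr)=5s_w+R_w.$$
This proves (7).

Combining (6) and (7),
$$\sum_{uv\in E(H)}\Pr[x\in C(u,v)]\le\sum_w(b_wq_w+5s_w+R_w)\le2Q+10\sigma\le22\sigma.$$
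Summing over $x$ proves the theorem. ∎

## 3. A hierarchy of regions

For $X\subseteq V$, let $r(u,X)$ be the maximum size of a *fan* from $u$ to $X$. This is a family of paths from $u$ to $X\setminus\{u\}$ that are disjoint except at $u$.

**Lemma 7.** Given $G$ and $k\ge1$, one can compute in polynomial time a rooted tree of depth $O(\log n)$ with $O(n)$ nodes. Its nodes are vertex sets called *regions*, its root is $V$, and every region $U$ satisfies the following.

1. The children of $U$ are disjoint subsets of $U$, and no edge joins two different children.
2. $|N(U)|\le2k$.
3. Let $X_U$ be $N[U]$ minus the union of the children of $U$. For every pair $u,v$ with $\kappa(u,v)\le k$,
$$\min\{r(u,X_U),r(v,X_U)\}\le4k.$$

*Proof.* For each pair $u,v$ with $\kappa(u,v)\le k$, fix a minimum $u$–$v$ vertex separator $S$ in $G-uv$. Then $|S|\le k$, and $|S|\le k-1$ if $uv\in E$. Partition $V\setminus(S\cup\{u,v\})$ into $L$ and $R$, where $L$ consists of the vertices reachable from $u$ in $G-uv-S$. In $G$, the sets $L$ and $R$ are separated by at most $k$ vertices: use $S$, together with $u$ if $uv\in E$.

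A tree decomposition is a tree $T$ with a nonempty subtree $T_x$ for each $x\in V$, such that the subtrees of adjacent vertices intersect. For a node or edge $e$ of $T$, write $B_e=\{x:e\in T_x\}$.

**Step 1: a tree decomposition.** We construct a tree decomposition such that

- $|B_e|\le k$ for every edge $e$ of $T$;
- $\min\{|B_t\cap L|,|B_t\cap R|\}\le k$ for every node $t$ and every pair $(L,R)$ fixed above.

Start with a single node. Suppose the second condition fails at $t_0$. Then $B_{t_0}$ contains disjoint sets $X_1,X_2$ of size $k+1$ that are separated by at most $k$ vertices.

By Menger's theorem, there are sets $V_1\supseteq X_1$ and $V_2\supseteq X_2$ with the following properties. Their union is $V$, and no edge joins $V_1\setminus V_2$ to $V_2\setminus V_1$. Their intersection $I$ has size at most $k$. There are disjoint $X_1$–$X_2$ paths $P_x$, one through each $x\in I$.

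Take two copies $T^1,T^2$ of $T$ and join the two copies of $t_0$ by an edge. A vertex $x\in V_i\setminus I$ gets the copy of $T_x$ in $T^i$. For $x\in I$, first extend $T_x$ by the path to $t_0$. Then give $x$ both copies of the extended subtree and the joining edge. This is a tree decomposition, and the set on the joining edge is $I$.

Let $B_e^i$ be the set at the $i$-th copy of a node or edge $e$. We claim that $|B_e^i|\le|B_e|$. By symmetry take $i=1$, and let $x\in B_e^1\setminus B_e$. Then $x\in I$, and $e$ lies on the path from $T_x$ to $t_0$. Consider the part of $P_x$ from $x$ to $X_2$. The subtrees of its vertices have a connected union that contains $T_x$ and $t_0$, and hence $e$. So this part has a vertex $y\ne x$ in $B_e$. This vertex lies in $V_2\setminus V_1$, so $y\notin B_e^1$. The paths are disjoint, so $x\mapsto y$ is injective. This proves the claim, and the first condition is preserved.

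For every node $t$ we also have $|B_t^1|+|B_t^2|\le|B_t|+2k$. At $t_0$, each copy has size at most $|B_{t_0}|-(k+1)+k<|B_{t_0}|$. Consider the potential
$$\Phi=\sum_t\max\{0,|B_t|-2k-1\}.$$
If both copies of $t$ contribute positively, their total is at most $|B_t|-2k-2$. Otherwise their total is at most the old contribution of $t$. At $t_0$ the decrease is strict in both cases, because $|B_{t_0}|\ge2k+2$.

Initially $\Phi\le n$, so there are at most $n$ steps. After each step, repeatedly contract any node into a neighbour whose set contains its own. This preserves the first condition, does not increase $\Phi$, and leaves $O(n)$ nodes. So the process takes polynomial time.

**Step 2: logarithmic depth.** We split $T$ recursively into subtrees called *pieces*, each with at most two edges of $T$ leaving it. In a piece $P$ we choose a node $t(P)$. The components of $P-t(P)$ are the child pieces.

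If at most one edge leaves $P$, choose a centroid of $P$. If two edges leave $P$, choose the node nearest to a centroid on the path between their inner endpoints. In both cases at most two edges leave each child. A child with more than half the nodes of $P$ must contain the centroid. Such a child has only one leaving edge, so it is halved at the next step. The depth is therefore $O(\log n)$.

The region of $P$ is $U=\{x:T_x\subseteq P\}$. Empty regions are discarded. Property 1 is immediate. If $y\in N(U)$, then $T_y$ contains an edge leaving $P$, which gives Property 2.

Finally, $X_U\subseteq N(U)\cup B_{t(P)}$. So for a pair with $\kappa(u,v)\le k$, one of $L,R$ contains at most $3k$ vertices of $X_U$. Suppose it is $L$. Every path of a fan from $u$ to $X_U$ ends in $L$, meets $S$, or uses the edge $uv$. Hence $r(u,X_U)\le4k$. The case of $R$ is symmetric. ∎

## 4. The oracle

**Proposition 8.** For $1\le k\le2n$, one can construct labels in expected polynomial time, with a test on two labels that accepts if $\kappa(u,v)\le k$ and rejects if $\kappa(u,v)>29k$. The total length is $O(n\log^4n)$ bits, and each label has $O((n/k)\log^4n)$ bits.

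*Proof.* Take the hierarchy of Lemma 7. The *home* of a vertex is the deepest region containing it. The *region of a pair* is the deeper of their two homes, with ties broken by vertex number.

Let $U$ be the region of the pair $u,v$, named so that $U$ is the home of $v$. Then $v\in X_U$, and neither vertex lies in a child of $U$. The test starts with three rules, applied in order.

1. If $|U|\le k$, accept. Here $\kappa(u,v)\le\deg v\le3k$.
2. If $u\notin X_U$, accept. Here $u\notin N[U]$, so $N(U)$ separates $u$ from $v$ and $\kappa(u,v)\le2k$.
3. If $r(u,X_U)>4k$ and $r(v,X_U)>4k$, reject. Here $\kappa(u,v)>k$ by Lemma 7.

Call the remaining pairs *undecided*.

**Reduction to the children of $U$.** For an undecided pair and a child $W$ of $U$, let $\lambda_W(u,v)$ be the maximum number of disjoint paths in $G[W]$ from $N(u)\cap W$ to $N(v)\cap W$. Put $\Lambda(u,v)=\sum_W\lambda_W(u,v)$. We claim that
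$$\Lambda(u,v)\le\kappa(u,v)\le\Lambda(u,v)+4k. \tag{9}$$

The first inequality holds because the children are disjoint and contain neither $u$ nor $v$.

For the second, take $\kappa(u,v)$ internally disjoint paths. Consider those with an interior vertex in $X_U$, together with the edge $uv$ if it is one of the paths. Since $u,v\in X_U$, truncating these paths gives a fan from $u$ to $X_U$, and also a fan from $v$ to $X_U$. So there are at most $4k$ of them.

Follow any other path from $v$. Its first interior vertex lies in $N[U]\setminus X_U$, and hence in some child $W$. Since $N(W)\subseteq X_U$, its whole interior lies in $W$. So there are at most $\Lambda(u,v)$ such paths. This proves (9).

**Heights.** Initially, call a pair *pending* if it is undecided and $\kappa(u,v)\le k$. We proceed in rounds. In round $i$, apply Theorem 6 to every non-root region $W$, with
$$G_0=G[W],\qquad Z=N(W),\qquad A_w=N(w)\cap W.$$
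Terminals are ordered by vertex number. The edges of $H$ are the pending pairs in $N(W)$ whose region is the parent of $W$.

For any undecided pair with region $U$, let $C^i(u,v)$ be the union of the resulting sets $C(u,v)$ over the children $W$ of $U$ with $u,v\in N(W)$. The other children have $\lambda_W(u,v)=0$. Lemma 5 applies whether or not the pair is pending, so
$$|C^i(u,v)|\ge\Lambda(u,v). \tag{10}$$

A pair stops being pending once $|C^i(u,v)|\le24k$. By Theorem 6 and (9), the expected average of $|C^i(u,v)|$ over the pending pairs is at most $22k$. By Markov's inequality, the expected number of pending pairs shrinks by a factor of $11/12$ in each round. After $O(\log n)$ rounds, none remains with high probability.

**Sampling.** Let $Y$ contain each vertex independently with probability $p=\min\{1,c_0\log n/k\}$, where $c_0$ is a large constant. The last rule of the test is:

4. Accept an undecided pair if and only if $|C^i(u,v)\cap Y|\le24.5\,pk$ for some round $i$.

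By Chernoff bounds, the following hold with high probability. The inequality in rule 4 is true for every set $C^i(u,v)$ of size at most $24k$. It is false for every such set of size more than $25k$. Also $|Y|=O((n/k)\log n)$.

Every undecided pair with $\kappa(u,v)\le k$ is then accepted. By (9) and (10), every accepted undecided pair has $\kappa(u,v)\le25k+4k=29k$.

**Labels.** The label of $w$ contains the following records, each of $O(\log n)$ bits.

- The number of $w$, and the name, depth and size of its home.
- For each region $U$ with $|U|>k$ and $w\in X_U$: the name of $U$, and whether $r(w,X_U)\le4k$.
- For each non-root region $W$ with $w\in N(W)$, each round $i$ and each $x\in Y\cap W$: the height $h_w(x)$, and whether $w$ marks $x$. This record has the key $(\text{parent of }W,\,i,\,x)$.

The first two kinds of record implement rules 1–3. For rule 4, compare the records with keys $(U,i,x)$ that occur in both labels.

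There are $O((n/k)\log n)$ regions of size more than $k$. A vertex of $X_U$ either has home $U$ or belongs to $N(U)$. So there are $O(n\log n)$ records of the second kind, and $O((n/k)\log n)$ in any one label.

Each $x\in Y$ lies in $O(\log n)$ regions, each with at most $2k$ neighbours. So there are $O(|Y|\,k\log^2n)=O(n\log^3n)$ records of the third kind. Any one label has $O(|Y|\log^2n)=O((n/k)\log^3n)$ of them.

Finally, check the sizes, check every answer against the true connectivities, and restart if a check fails. ∎

**Proof of Theorem 1.** Store component numbers to recognize $\kappa(u,v)=0$. Apply Proposition 8 for $k=\lfloor(30/29)^i\rfloor$, $i=0,1,\dots$, up to the first value that is at least $n$. Return $29k$ for the smallest $k$ whose test accepts.

Acceptance implies $\kappa(u,v)\le29k$. Some threshold lies between $\kappa(u,v)$ and $\frac{30}{29}\kappa(u,v)$, and its test accepts. So the answer is at most $30\kappa(u,v)$. The total length is $O(n\log^5n)$.

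Keep the records sorted. A query scans the shorter label and uses binary search in the longer one. This takes polylogarithmic time on average over all pairs. Only $O(\sqrt n\log^2n)$ labels are longer than $\sqrt n\log^3n$ bits. Store the answers for all pairs of these vertices in a table of $O(n\log^5n)$ bits. Every query then takes $\tilde O(\sqrt n)$ time. ∎

**Proof of Corollary 4.** Use the labels of Izsak and Nutov [9] for connectivities up to $\sqrt n$, and Proposition 8 for the thresholds above $\sqrt n$. Every label has $\tilde O(\sqrt n)$ bits.

For the lower bound, let $x$ be a $t\times t$ Boolean matrix. Take vertices $a_1,\dots,a_t,b_1,\dots,b_t$ and $t$ further blocks of $\lceil\alpha t\rceil$ vertices each. Join $b_j$ to all of block $j$. Join $a_i$ to all of block $j$ if $x_{ij}=1$.

If $x_{ij}=1$, then $\kappa(a_i,b_j)\ge\alpha t$. Otherwise the other $t-1$ vertices $a_{i'}$ separate $a_i$ from $b_j$. So $2t$ labels determine $t^2$ arbitrary bits. Taking $t=\Theta(\sqrt{n/\alpha})$ completes the proof. ∎

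Replacing each block by one vertex of capacity $\lceil\alpha t\rceil$ shows that graphs with vertex capacities need $\Omega(n^2)$ bits for every approximation factor. So unit capacities are essential in Theorem 1.

## 5. Lower bounds

### 5.1 Switching networks

A *switching network* is a directed acyclic graph with four disjoint sets of distinguished vertices: *sources*, *sinks*, *row gates* and *column gates*. Sources have no entering arcs, and sinks have no leaving arcs. A *row setting* closes some of the row gates, and a *column setting* closes some of the column gates. The other gates are open. The *flow* under two such settings is the maximum number of vertex-disjoint source–sink paths that avoid all closed gates.

The network *indexes $K$ bits with value $F$* if there is a row setting for each $x\in\{0,1\}^K$ and a column setting for each $j\in[K]$ such that the flow is $F$ when $x_j=0$, and $0$ when $x_j=1$.

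**Lemma 9.** Suppose an $M$-vertex network indexes $K$ bits with value $F$, where $1\le K\le F/4$. Then, for $n\ge4M$, a $(1+\frac F{5M})$-approximate oracle on $n$-vertex graphs needs $\Omega(nKF/M)$ bits.

*Proof.* Call a network vertex *inner* if it is neither a source nor a sink. Build an undirected bipartite graph with sides $P,Q$ as follows.

- Each non-sink $z$ has a copy $z^+\in P$, and each non-source $z$ has a copy $z^-\in Q$.
- Each arc $y\to z$ gives an edge $y^+z^-$, and each inner vertex $z$ gives an edge $z^+z^-$.
- Each row gate $z$ has a pendant vertex $z^*\in Q$ joined to $z^+$.
- Each column gate $z$ has a pendant vertex $z^*\in P$ joined to $z^-$.

Take any $\lfloor F/4\rfloor\times K$ Boolean matrix $(x_{ij})$. For each row $i$, add a vertex $a_i$ joined to all of $P$. For each row gate $z$, also join $a_i$ to $z^*$ if the setting for row $i$ leaves $z$ open, and to $z^-$ if it closes $z$.

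Similarly, for each column $j$, add a vertex $b_j$ joined to all of $Q$. For each column gate $z$, also join $b_j$ to $z^*$ if setting $j$ leaves $z$ open, and to $z^+$ if it closes $z$. The graph has at most $4M$ vertices.

First consider the subgraph induced by $P\cup Q\cup\{a_i,b_j\}$. Let $g$ be the number of gates, $g'$ the number of closed gates, $\iota$ the number of inner vertices, and $\phi$ the flow.

The vertices $a_i,b_j$ have exactly one common neighbour per gate. A set separates them if and only if it contains these common neighbours and covers all $P$–$Q$ edges. By the theorems of Menger and Kőnig, their connectivity is $g$ plus the size of a maximum $P$–$Q$ matching that avoids the common neighbours.

After the common neighbours are removed, each closed gate has one remaining copy, with its pendant vertex. Some maximum matching uses all $g'$ of these pendant edges. Removing their endpoints leaves the bipartite graph of the network with its closed gates deleted, and with no pendant vertices $z^*$.

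In that graph, the edges $z^+z^-$ form a matching of size $\iota-g'$. Families of disjoint augmenting paths for this matching correspond exactly to families of disjoint source–sink paths. So the maximum matching there has size $\iota-g'+\phi$. The connectivity in the induced subgraph is therefore
$$g+g'+(\iota-g'+\phi)=\kappa_0+\phi,\qquad\text{where }\kappa_0=g+\iota\le2M.$$

The other row and column vertices number at most $F/2$, so they raise the connectivity by at most $F/2$. Thus
$$x_{ij}=0\ \Rightarrow\ \kappa(a_i,b_j)\ge\kappa_0+F,\qquad x_{ij}=1\ \Rightarrow\ \kappa(a_i,b_j)\le\kappa_0+F/2.$$
Since $F\le M/2$, we have $(1+\frac F{5M})(\kappa_0+F/2)<\kappa_0+F$. So the oracle determines every entry of the matrix.

Take $\lfloor n/(4M)\rfloor$ disjoint copies with independent matrices, and pad with isolated vertices. The oracle then encodes $\Omega(nKF/M)$ arbitrary bits. If each answer is correct with probability $2/3$, the same bound follows from Fano's inequality applied to each entry of uniformly random matrices. ∎

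Both of our networks consist of layers, each a copy of a state space $\Sigma$. Given maps $\tau_e:\Sigma\to\Sigma$ indexed by $e\in\mathbb F_p$, a *switch* between two consecutive layers has one gate $(\omega,e)$ for each $\omega\in\Sigma$ and $e\in\mathbb F_p$. Its arcs are $\omega\to(\omega,e)\to\tau_e(\omega)$. A switch has $p|\Sigma|$ gates.

### 5.2 Proof of Theorem 2

Let $p\ge5$ be a prime and let $2\le m\le p$. Let $f:\mathbb F_p^m\to\mathbb F_p$ be a homogeneous polynomial of degree $p-1$. The coefficient of $t^{p-1}$ in $f(z+tv)$ is $f(v)$. The sum $\sum_{t\in\mathbb F_p}t^e$ is $0$ for $0\le e<p-1$, and is $-1$ for $e=p-1$. Hence
$$\sum_{t\in\mathbb F_p}f(z+tv)=-f(v)\qquad\text{for all }z,v. \tag{11}$$

As functions, these polynomials form a space of dimension $\binom{p+m-2}{m-1}\ge(p/m)^{m-1}$. Put $K=\lfloor(p/m)^{m-1}\rfloor$. There are then points $v_1,\dots,v_K$ whose evaluation functionals are linearly independent. For each $x\in\{0,1\}^K$, choose $f_x$ in the space with $f_x(v_j)=x_j$ for all $j$.

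Take $\Sigma=\mathbb F_p^m\times\mathbb F_p$, with states $(z,s)$. The network has $p$ phases. Each phase consists of the following switches.

- First comes a *read switch*, made of row gates. Its map $\tau_e$ adds $e$ to $s$. Row setting $x$ opens exactly the gates with $e=f_x(z)$.
- Then come $m$ *move switches*, made of column gates. In the $l$-th one, $\tau_e$ adds $e$ to coordinate $l$ of $z$. Column setting $j$ opens exactly the gates with $e=(v_j)_l$.

The sources and sinks are the states with $s=0$ in the first and last layers, respectively.

Under settings $x$ and $j$, each switch acts as a permutation of $\Sigma$. By (11), the source $(z,0)$ is carried to $(z,-x_j)$. So the network indexes $K$ bits with value $F=p^m\ge4K$. It has $M=\Theta(mp^{m+3})$ vertices.

For each $m$, choose a prime $p\in[m^c,2m^c]$. Take the largest $m$ with $4M\le n$. Then $\log n=(c+o(1))\,m\log m$, and so
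$$K=n^{1-1/c-o(1)},\qquad M/F=O(m^{3c+1})=o\bigl((\log n)^{3c+1}\bigr).$$
For large $n$, Lemma 9 applies and gives $\Omega(nKF/M)=n^{2-1/c-o(1)}$ bits. ∎

### 5.3 Proof of Theorem 3

We now need $M/F$ to be an absolute constant. We use the following theorem of Grolmusz [7].

> There is a constant $c_1>0$ such that, for all large $m$ and $K=\lfloor\exp(c_1\log^2m/\log\log m)\rfloor$, there are vectors $v_1,\dots,v_K\in\mathbb Z_6^m$ with $\langle v_l,v_j\rangle=0$ if and only if $l=j$.

The element $3$ has order $6$ in $\mathbb F_7^*$. For $x\in\{0,1\}^K$, define $f_x:\mathbb Z_6^m\to\mathbb F_7$ by $f_x(z)=\sum_lx_l3^{\langle v_l,z\rangle}$. Summing geometric series gives
$$\sum_{t=0}^5f_x(z+tv_j)=6x_j3^{\langle v_j,z\rangle}, \tag{12}$$
which is zero exactly when $x_j=0$.

It remains to let a column setting select the move $z\mapsto z+v_j$ using a constant number of layers. Let $d=2\lceil8\ln K\rceil$. By Hoeffding's inequality and a union bound, there are vectors $w_1,\dots,w_K\in\{\pm1\}^d$ with $|\langle w_l,w_j\rangle|\le d/2$ for $l\ne j$. Put
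$$J=\{0,\dots,d/2-1\}\subseteq\mathbb Z_{2d},\qquad\Sigma=\mathbb Z_6^m\times\mathbb F_7\times\mathbb Z_{2d}^d.$$
Write states as $(z,s,y)$. After an initial layer, the network has phases $t=0,\dots,5$. Phase $t$ has two steps.

- A read switch leads to a layer $\Sigma'_t$. As before, it consists of row gates, and under row setting $x$ it adds $f_x(z)$ to $s$.
- Arcs $(z,s,y)\to(z+v_l,\,s,\,y+w_l)$, for all $l\in[K]$, lead from $\Sigma'_t$ to a layer $\Sigma''_t$.

Identity arcs lead from $\Sigma''_5$ to a final layer. The sources and sinks are the states with $s=0$ in the initial and final layers, respectively.

All vertices of $\Sigma'_t$ and $\Sigma''_t$ are column gates. Column setting $j$ opens a state of $\Sigma'_t$ exactly when $\langle y,w_j\rangle\in td+J$. It opens a state of $\Sigma''_t$ exactly when $\langle y,w_j\rangle\in(t+1)d+J$. These conditions are taken modulo $2d$.

An arc of index $l$ can join two open states only if
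$$\langle w_l,w_j\rangle\in d+J-J=\{d/2+1,\dots,3d/2-1\}\pmod{2d}.$$
This forces $l=j$. Conversely, $\langle w_j,w_j\rangle=d$, so the arc of index $j$ takes every open state to an open state.

Exactly a quarter of the sources have $\langle y,w_j\rangle\in J$. Each of these has a unique path to the final layer that avoids closed gates, and the other sources have none. These paths are disjoint, because every step is injective. By (12), they all end at sinks if $x_j=0$, and none does if $x_j=1$. So the network indexes $K$ bits with value
$$F=6^m(2d)^d/4=|\Sigma|/28.$$

The number of vertices is $M=(1+6\cdot9+1)|\Sigma|=1568F$. Hence $F/(5M)=1/7840>10^{-4}$. Since $d=O(\log^2m)$, we have $M=2^{\Theta(m)}$, and $K\le F/4$ for large $m$.

Take the largest $m$ with $4M\le n$, so that $m=\Theta(\log n)$. Lemma 9 gives $\Omega(nK)$ bits, which is the claimed bound. ∎

## 6. Open problems

The best approximation factor achievable in $\tilde O(n)$ bits lies between $1.0001$ and $30$. We have not optimized either constant. We do not know whether some fixed factor greater than 1 requires $n^{1+\Omega(1)}$ bits. Our construction computes minimum cuts for all pairs, and it remains open whether a constant-factor oracle of near-linear size can be built in almost-linear time.
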